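\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\F{\mathbf F}\def\T{\mathbf T}
\def\Prob{\mathbf P}\def\Exp{\mathbf E}
\def\Of{\mathcal O}\def\cN{\mathcal N}\def\cK{\mathcal K}\def\cC{\mathcal C}
\def\cV{\mathcal V}\def\cE{\mathcal E}\def\cR{\mathcal R}\def\cH{\mathcal H}
\def\m{\mathfrak m}\def\n{\mathfrak n}\def\fa{\mathfrak a}
\def\rhobar{\overline{\rho}}\def\Qbar{\overline{\Q}}\def\eps{\varepsilon}
\def\GL{\mathrm{GL}}\def\Gal{\mathrm{Gal}}\def\Aut{\mathrm{Aut}}
\def\Sur{\mathrm{Sur}}\def\Frob{\mathrm{Frob}}\def\reg{\mathrm{reg}}
\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title{On the Distribution of Hecke Algebras in Weight Two}
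\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f$ be a weight two newform with coefficients in $\Qbar_p$, and let $K_f$
be the field that they generate over $\Q_p$. Calegari and Emerton \cite{CE}
asked how $K_f$ behaves when the residual representation is held fixed and the
level moves. Their test case is that of Mazur \cite{mazur}: the level $N_0$ is
prime, $p$ exactly divides the numerator of $(N_0-1)/12$, and
$a_\ell(f)\equiv 1+\ell$. There is then one such $f$ up to conjugacy, and $K_f$
is totally ramified, of some degree $e$. They show that for $p=2$ the number $e$
is determined by the $2$-part of the class number of $\Q(\sqrt{-N_0})$, and for
odd $p$ they relate the condition $e=1$ to class groups. Behind their work lies
Mazur's question (\cite{mazur}, p.~140) of whether anything general can be said
about such degrees.

Much is now known about individual levels. There are explicit criteria for small
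values of $e$ \cite{merel,lec,LMP}, and Wake and Wang-Erickson \cite{WWE}
express $e$ in terms of Massey products. They ask whether these products are
uniformly random, in which case the value $e$ would occur with probability
$(p-1)/p^e$. For irreducible residual representations, Khare and Ramakrishna
\cite{KR} construct levels at which the deformation ring is a prescribed totally
ramified valuation ring, and Ray and Weston \cite{RW} study statistical questions
with the help of heuristics. The density theorems known to us, such as that of
Koymans \cite{koymans} for $p=2$, see only the first few values of~$e$.

In this paper we prove a distribution law to all orders, for squarefree levels.
The density of a subset of a set $\cN$ of integers will mean the limit of its
proportion among the elements of $\cN$ up to $X$. For a reduced finite flat
$\Z_p$-algebra $R$, put
$$\mu(R)=\frac{|\disc R|_p}{\#\Aut(R)},\qquad\text{and put}\qquad
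\eta=\prod_{i\ge1}(1-p^{-i}),\qquad \eta^-=\prod_{i\ge1}(1-p^{1-2i}).$$
In each of the next two theorems we specify a set of weight two newforms on
$\Gamma_0(N_0N)$. We let $\T_N\subset\prod_f\Qbar_p$ be the $\Z_p$-algebra
generated by the elements $(a_\ell(f))_f$, for primes $\ell\nmid pN_0N$.

\begin{theorem}\label{thm:E}
Let $p\ge5$, and let $N_0$ be a prime with $p\,\|\,N_0-1$. Let $\cN$ be the set
of squarefree integers with an even number of prime factors, none of them
congruent to $0$ or $\pm1$ modulo $p$. For $N\in\cN$, consider the newforms of
level $N_0N$ with $a_\ell(f)\equiv1+\ell$ for all $\ell\nmid pN_0N$. There is a
subset $\cN^\reg\subset\cN$, of density $\prod_{i\ge1}(1-p^{-2i-1})>0.99$, with
the following properties.
\begin{itemize}
\item[(i)] If $N\in\cN^\reg$, then there is exactly one such $f$ up to
$G_{\Q_p}$-conjugacy, $K_f$ is totally ramified, and $\T_N$ is its ring of
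integers.
\item[(ii)] For every totally ramified finite extension $K'$ of $\Q_p$, the set
of $N\in\cN^\reg$ with $K_f\cong K'$ has density $\eta^-\mu(\Of_{K'})$ in $\cN$.
\item[(iii)] For every $e\ge1$, the set of $N$ with $[K_f:\Q_p]=e$ has density
$(p-1)/p^e$ in $\cN^\reg$.
\end{itemize}
\end{theorem}

The case $N=1$ is the situation of \cite{CE}, and (iii) is the law proposed in
\cite{WWE}. Away from Eisenstein primes we can determine the distribution of the
entire Hecke algebra.

\begin{theorem}\label{thm:S}
Let $p\ge7$, and let $\rhobar:G_\Q\to\GL_2(\F_p)$ be surjective and finite at
$p$, with cyclotomic determinant and squarefree conductor $N_0$. Let $\cN$ be the
set of squarefree products of primes $q\nmid pN_0$ satisfying
$$q\not\equiv\pm1\bmod p,\qquad \Trace\rhobar(\Frob_q)=\pm(1+q).$$
For $N\in\cN$, consider the newforms of level $N_0N$ that give rise to $\rhobar$.
Let $R$ be any reduced, finite flat, local complete intersection over $\Z_p$ with
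residue field $\F_p$. Then the set of $N\in\cN$ with $\T_N\cong R$ has density
$$\prod_{i\ge1}(1-p^{-i})\cdot\frac{|\disc R|_p}{\#\Aut(R)}.$$
These densities add up to $1$.
\end{theorem}

\begin{cor}\label{cor:fields}
In the setting of Theorem~\ref{thm:S}, every finite extension of $\Q_p$ occurs as
a field $K_f$ for a positive proportion of levels. On the other hand, for every
$\eps>0$ the degrees $[K_f:\Q_p]$ are bounded outside a set of levels of density
less than $\eps$.
\end{cor}

Our method needs the level to have many prime factors, and it does not settle the
conjectural law at prime level. Nor do we describe $\T_N$ at the levels, fewer
than one percent, that lie outside $\cN^\reg$.

We now describe the argument. The relevant deformation ring has one variable
$x_q$ and one relation $Y_q$ for each prime $q$ dividing $N$, apart from a few
that are set aside. The variable measures the monodromy at $q$, and the relation
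says that Frobenius at $q$ has an eigenvalue $\pm1$. We show that these equations
behave like random power series. Their linear terms are power residue symbols,
which can be handled by the large sieve. In the Eisenstein case a reciprocity law
makes the linear terms alternating, which is why $\eta^-$ replaces $\eta$.

The higher coefficients are analogues of the arithmetic Milnor invariants of
\cite{morishita}, and are not individually governed by any Frobenius element.
Suppose, however, that we have $k$ pairs of primes $z_l,z_l'$ which the
coefficients of lower order cannot tell apart. Giving opposite monodromy to $z_l$
and $z_l'$ produces a true representation over
$\F_p[\eps_1,\dots,\eps_k]/(\eps_l^2)$. Its Frobenius eigenvalues compute
alternating sums of coefficients of degree $k$. Since $\mathfrak{sl}_2$ is
perfect, its image is large, and these sums are equidistributed for every $k$.

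The idea of controlling differences over a grid of primes, the Ramsey argument
that supplies the grids, and the division of the integers into boxes all come
from Smith's work \cite{smith} on $2^\infty$-class groups. Our theorems may be
seen as a nonlinear counterpart of his. The auxiliary primes are Ramakrishna's
\cite{ram}, and reciprocity between two of them is used as in \cite{KLR}. We
identify the limit by its moments, as in \cite{wood,SW}. The appearance of the
discriminant has precedents in \cite{serremass,caruso}.

Section~\ref{sec:galois} contains the Galois theory, and Section~\ref{sec:random}
the random model. Sections~\ref{sec:linear} and~\ref{sec:higher} treat the linear
and the higher terms respectively. The theorems are deduced in
Section~\ref{sec:proofs}.

\section{Some Galois-theoretic calculations}\label{sec:galois}

We refer to the settings of Theorems~\ref{thm:E} and~\ref{thm:S} as (E) and (S).
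Coefficient rings are complete Noetherian local $\Z_p$-algebras with residue field
$\F_p$, and $\m$ denotes the maximal ideal. We write $\chi$ for the cyclotomic
character and $\omega$ for its reduction.

In case (E), let $\cH\subset H^1(G_\Q,\F_p(-1))$ consist of the classes that are
unramified outside $N_0$ and trivial on $G_p$. By Herbrand's theorem a nonzero
class in $\cH$ is ramified at $N_0$, so $\dim\cH\le1$. Ribet's lemma
(\cite{ribet}, Prop.~2.1), applied to Mazur's cusp form, shows that $\cH\ne0$.
Here we use that a finite flat extension of $\mu_p$ by $\Z/p$ over $\Z_p$ splits.
We let
$\rhobar=\left(\begin{smallmatrix}\omega&0\\ *&1\end{smallmatrix}\right)$
be the resulting nonsplit extension.

In both cases $\rhobar$ has only scalar endomorphisms. Let $K$ be the field it
cuts out, and let $W$ be its trace zero adjoint. In case (S), the modules $W$ and
$W(1)$ are irreducible and not isomorphic. In case (E), $W$ is uniserial, its
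socle being the lower left corner. In both cases the matrix $E_{12}$ generates
$W$ as a Galois module, and
\begin{equation}\label{eq:h1}
H^1(\Gal(K/\Q),W(1))=0.
\end{equation}
In case (S) this holds for $W$ as well, by \cite{DDT}, Lemma~2.48. In case (E) the
first cohomology of the unipotent radical in $W(1)$ is a line, on which the torus
acts by $\omega^3\ne1$.

Call a prime $q\nmid pN_0$ \emph{admissible} if $q\not\equiv\pm1\bmod p$ and
$\rhobar(\Frob_q)$ has eigenvalues $\epsilon_q q$ and $\epsilon_q$, with
$\epsilon_q=\pm1$. These are the primes allowed in the two theorems. Choose a
decomposition group $G_q$, a Frobenius element $\phi_q$ with
$\rhobar(\phi_q)=\epsilon_q\diag(q,1)$, and a generator $\tau_q$ of tame inertia.
The lifts of $\rhobar|_{G_q}$ with determinant $\chi$ are, in a basis lifting the
given one,
\begin{equation}\label{eq:local}
\phi_q\mapsto\begin{pmatrix}q\beta^{-1}&0\\0&\beta\end{pmatrix},\qquad
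\tau_q\mapsto\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad x(\beta^2-1)=0
\end{equation}
(see \cite{ram,taylor}). Fix $g_0\in G_\Q$ such that the lower left entry of
$\rhobar(g_0)$ is nonzero. For a global deformation $\rho$, put
$$x_q=\Trace\rho(g_0\tau_q)-\Trace\rho(g_0),\qquad y_q=\epsilon_q\beta-1.$$
Then $x_q$ is a unit multiple of $x$, and the relation in \eqref{eq:local} reads
$x_qy_q=0$. The spaces $H^1(G_q,W)$ and $H^1(G_q,W(1))$ are two dimensional, and
their unramified subspaces are lines. An unramified class is detected by one entry
of its value at $\phi_q$: the lower right for $W$, and the lower left for $W(1)$.

For disjoint finite sets $B,S$ of admissible primes, let $R_B^S$ be the universal
ring for deformations of $\rhobar$ that
\begin{enumerate}
\item have determinant $\chi$ and are finite flat at $p$;
\item are unipotent on inertia at the primes dividing $N_0$;
\item satisfy $y_q=0$ for $q\in B$;
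\item are unramified at all other primes not in $S$.
\end{enumerate}
We omit $S$ when it is empty, and write $R_N$ for $R_B$ when $B$ is the set of
prime factors of $N$. The local conditions defining $R_B$ are formally smooth. Their
tangent spaces have dimension $h^0(G_v,W)$, except at $p$, where the dimension is
one more (\cite{CHT}, \S2.4; \cite{taylor}). By Wiles' formula, the dimension of
the dual Selmer group of $R_B$ exceeds that of its Selmer group by
$h^0(G_\Q,W(1))$. This is $0$ in case (S) and $1$ in case (E).

Call $B$ a \emph{base} if $R_B=\Z_p$ in case (S), or $R_B=\F_p$ in case (E).

\begin{lemma}\label{lem:base}
(i) In case (S), if the Selmer group of $R_B$ vanishes then $B$ is a base.
Otherwise there is a set of admissible primes of positive density, any one of
which lowers its dimension when added to $B$.

(ii) In case (E), if $q_0$ is admissible and is not a $p$th power modulo $N_0$,
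then $\{q_0\}$ is a base.
\end{lemma}

\begin{proof}
Part (i) is Ramakrishna's argument. If both Selmer groups vanish, then $R_B=\Z_p$.
Otherwise take nonzero classes in each. By \eqref{eq:h1} and its analogue for $W$,
together they map $G_K$ onto $W\oplus W(1)$. Hence a positive density of
admissible $q$ have both classes locally nonzero. Relaxing the condition at such a
$q$ does not enlarge the Selmer group, and imposing $y_q=0$ then cuts it down.

For (ii), we must show that $R_{\{q_0\}}$ has no quotient $A$ of length two. Let
$\rho$ be the deformation over such a quotient, and let $\m_A=(\eps)$. The upper
right entry of $\rho$ is $\eps$ times a cocycle with values in $\F_p(1)$. The
corresponding extension is a subquotient of $\rho$, so is flat at $p$, and is the
Kummer class of some $q_0^iN_0^j$. It is trivial on $G_{N_0}$, because that group
preserves the line fixed by inertia. So $i\equiv j\equiv0\bmod p$, and we may take
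$\rho$ lower triangular, with diagonal $(\chi\psi^{-1},\psi)$.

The character $\psi$ has order dividing $p$. It is unramified at $p$ by flatness,
and at $q_0$ because $q_0\not\equiv1\bmod p$. Since $y_{q_0}=0$ we have
$\psi(\phi_{q_0})=1$, and hence $\psi=1$. The tame relation at $N_0$ now gives
$N_0^2=1$ in $A$, so $A=\F_p[\eps]$. Finally $H^1(G_{q_0},\F_p(-1))=0$, so the
extension class of $\rho$ lies in $\cH\otimes A$. Thus $\rho$ is the trivial
deformation, which is a contradiction.
\end{proof}

Fix a base $B$ and a finite set $S$ of admissible primes disjoint from it. Put
$\Lambda=\Z_p[[x_q:q\in S]]$, with maximal ideal $\n$. Since $R_B^S/(x_q)_{q\in S}=R_B$,
the natural map $\Lambda\to R_B^S$ is surjective. Let $\fa$ be its kernel, choose
lifts $Y_q\in\Lambda$ of the $y_q$, and write
$$Y_q\equiv b_q\,p+\sum_{q'\in S}M_{qq'}x_{q'}\bmod\n^2,\qquad b_q,\,M_{qq'}\in\F_p.$$

\begin{prop}\label{prop:pres}
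In case (S), $\fa$ is generated by the $x_qY_q$. In case (E), it is generated by
these and one further element $H$. We may assume that $H(0)=p$ and $Y_q(0)=0$, and
there are then $u_q\in\F_p^\times$ for which the matrix $(u_qM_{qq'})$ is
alternating.
\end{prop}

\begin{proof}
A nonzero functional $\xi$ on $\fa/\n\fa$ defines a quotient $\widetilde R$ of
$\Lambda$ that is an extension of $R_B^S$ by $\F_p$. The universal deformation
lifts to $\widetilde R$ locally at $p$, at $N_0$ and at $B$, within the prescribed
conditions. By \eqref{eq:local}, it lifts locally at $q\in S$ if and only if
$\xi(x_qY_q)=0$. In that case we can choose the local lift so that
$\Trace(\rho(g_0)(\rho(\tau_q)-1))$ is the image of the variable $x_q$. Changing
the lift by an unramified class preserves this property.

Suppose that $\xi$ kills every $x_qY_q$. We seek a global lift that agrees with the
local ones up to the Selmer conditions of $R_B$, which are the unramified
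conditions at $S$. By Poitou--Tate duality, the obstruction lies in the dual of the
dual Selmer group of $R_B$, and it is linear in $\xi$. It cannot vanish, since a
lift would give a $\Lambda$-algebra section of $\widetilde R\to R_B^S$. So the
number of further generators of $\fa$ is at most the dimension of that group,
which is $0$ or $1$.

In case (E), the equality $R_B=\F_p$ allows us to take $H(0)=p$. Subtracting
multiples of $H$ then gives $Y_q(0)=0$. Now let $\xi$ be arbitrary, and pair the
global obstruction in $H^2(G_\Q,W)$ with a generator of $H^0(G_\Q,W(1))$. The sum
of the local invariants is zero. For $q\in S$ this generator spans $H^0(G_q,W(1))$.
So the invariant at $q$ is a linear function of $\xi$ with the same kernel as
$\xi\mapsto\xi(x_qY_q)$, and equals $u_q\,\xi(x_qY_q)$ for some
$u_q\in\F_p^\times$. The other invariants vanish. Hence
$$\sum_{q\in S}u_qx_qY_q\in\n\fa\subset\n H+\n^3.$$
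The ring $\Lambda/H$ is regular, with parameters $x_q$. So the quadratic form
$\sum u_qM_{qq'}x_qx_{q'}$ is zero.
\end{proof}

In case (E) we write $H\equiv p+\sum h_qx_q\bmod\n^2$. The point of using one large
set $S$ is that a single collection of power series serves all levels. If the prime
factors of $N$ are those in $B$ together with $q_1,\dots,q_r\in S$, we set the other
variables to zero, write $x_i=x_{q_i}$, and obtain
\begin{equation}\label{eq:RN}
R_N=\Z_p[[x_1,\dots,x_r]]/(Y_{q_1},\dots,Y_{q_r}),
\end{equation}
with the additional relation $H$ in case (E).

In case (E), we define $\cN^\reg$ to be the set of $N\in\cN$ that have a prime
factor which is not a $p$th power modulo $N_0$, and for which the maximal ideal of
$R_N$ is principal.

\begin{prop}\label{prop:RT}
In case (S), if the prime factors of $N$ include a base, then $R_N\cong\T_N$. In
case (E), if $N\in\cN^\reg$, then $R_N\cong\T_N$, and this is the ring of integers
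of a totally ramified extension of $\Q_p$.
\end{prop}

\begin{proof}
In both cases $R_N$ is generated by traces, because the $x_q$ are differences of
traces.

In case (S), $\rhobar$ is modular \cite{KW}. By the theorem of Wiles and
Taylor--Wiles (\cite{DDT}, Thm.~3.42), the deformation ring with no condition at the
primes dividing $N$ is finite, flat and reduced, and its $\Qbar_p$-points come from
newforms. Its quotient $R_N$ is therefore finite, hence flat by \eqref{eq:RN}, and
hence reduced. By the Weil bound, the newforms with $y_q=0$ are those ramified at
$q$. So the points of $R_N$ are the newforms of level $N_0N$, and $R_N=\T_N$.

In case (E) we use a theorem of Ribet (\cite{yoo}, Thm.~1.3(1)): if $p\ge5$ divides
$\varphi(N')$, where $N'$ is prime to $p$ and is a product of an odd number of
distinct primes, then there is a newform of level $N'$ with
$a_\ell\equiv1+\ell$. So the set of forms $f$ that we consider is not empty. Each
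of them has a lattice whose reduction is a nonsplit extension of $\omega$ by $1$.
The extension class lies in the span of $\cH$, since $H^1(G_q,\F_p(-1))=0$ for
$q\mid N$. Thus $f$ gives a point of $R_N$, and $R_N$ surjects onto $\T_N\ne0$. A
ring with principal maximal ideal and a point in characteristic zero is a discrete
valuation ring, so the surjection is an isomorphism.
\end{proof}

We next interpret the linear terms. By a \emph{tangent vector} we mean a nonzero
functional $v$ on $\n/\n^2$ that kills $\fa$. We give it the coordinates $v_0=v(p)$
and $v_q=v(x_q)$. It defines a quotient of $R_B^S$ of length two, with maximal ideal
$\F_p\eps$, and a representation $\rho_v$ over that quotient. This representation is
ramified at $q\in S$ only if $v_q\ne0$, and
\begin{equation}\label{eq:yv}
y_q(\rho_v)=\Bigl(b_qv_0+\sum_{q'}M_{qq'}v_{q'}\Bigr)\eps.
\end{equation}
Let $F$ be the fixed field of the group of $g\in G_\Q$ with
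$\rhobar(g)=\pm\diag(*,1)$. Each $\phi_q$ is the Frobenius element of a degree one
prime of $F$.

\begin{lemma}\label{lem:linear}
(i) The image of $\rho_v$ contains $1+\eps W$. If $v_q\ne0$ for some $q\in S$, then
this subgroup is generated by the inertia groups above $q$.

(ii) For $q\in S$ there is a homomorphism $\psi_q:G_F\to\F_p$, unramified away from
$p$, $N_0$, $B$ and $q$ and ramified at some prime above $q$, such that
$M_{q'q}=\psi_q(\phi_{q'})$ for $q'\ne q$.

(iii) In case (S), there are $u_q\in\F_p^\times$ and classes $g_q\in H^1(G_\Q,W(1))$,
ramified at $q$ and at no other prime of $S$, with the following properties. The
lower left entry of $g_q$ defines a homomorphism $\psi_q^*:G_F\to\F_p$, and
$M_{qq'}=u_{q'}\psi_q^*(\phi_{q'})$ for $q'\ne q$. Every nontrivial linear
combination of $\psi_q$ and $\psi_q^*$ has the ramification properties in (ii).

(iv) In case (E), the condition $h_q\ne0$ holds for a positive density of admissible
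primes. It depends only on $\Frob_q$ in a $p$-extension of $K$ that is Galois over
$\Q$, independent of $S$, and unramified away from $p$, $N_0$ and $B$.
\end{lemma}

\begin{proof}
If $v_q\ne0$, then (i) holds because $E_{12}$ generates $W$. Otherwise we are in case
(S) and $\rho_v$ is defined over $\Z/p^2$. The $p$th power of a lift of $1+E_{12}$ is
then $1+pE_{12}$, and (i) follows again.

For (ii), take $v_q=1$ and $v_{q'}=0$ for $q'\neq q$, with $v_0=0$ in case (S) and
$v_0=-h_q$ in case (E). On $G_F$ the off-diagonal entries of $\rho_v$ lie in
$(\eps)$, so its lower right entry is a character $\pm(1+\psi_q\eps)$. Now apply
\eqref{eq:yv} and (i).

In case (S), let $f_q\in H^1(G_\Q,W)$ be the class of this $\rho_v$. By Wiles'
formula, relaxing the dual Selmer conditions at $q$ gives a one dimensional space,
spanned by a class $g_q$ that is ramified at $q$. Scale it so that its local pairing
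at $q$ with an unramified class $f$ is the lower right entry of $f(\phi_q)$. The sum
of the local pairings of $f_{q'}$ and $g_q$ is zero, and only $q$ and $q'$ contribute.
The first contribution is $M_{qq'}$. The second is $\psi_q^*(\phi_{q'})$ times a
nonzero scalar that depends only on $f_{q'}$. Finally, the inertia groups above $q$
generate $W\oplus W(1)$ under $(f_q,g_q)$, since the two modules are irreducible and
not isomorphic. This proves (iii).

In case (E), we have $h_q\ne0$ exactly when the Selmer group of $R_B^{\{q\}}$
vanishes. By duality, this happens exactly when a generator $g$ of the dual Selmer
group of $R_B$ is nonzero on $G_q$. By \eqref{eq:h1}, $g(G_K)$ is a nonzero submodule
of $W(1)$, so it contains the lower left corner. Part (iv) follows, with the field cut
out by $g|_{G_K}$.
\end{proof}

\section{Random complete intersections}\label{sec:random}

Let $\cR_r=\Z_p[[x_1,\dots,x_r]]/(f_1,\dots,f_r)$, where the $f_i$ are independent and
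Haar distributed in the maximal ideal $\n$. Let $R$ be as in Theorem~\ref{thm:S}.

\begin{lemma}\label{lem:mass}
There is an integer $\kappa\ge2$ such that any ring of the form
$R'=\Z_p[[x_1,\dots,x_r]]/(f_1,\dots,f_r)$ with $R'/\m^{\kappa+1}\cong R/\m^{\kappa+1}$
is isomorphic to $R$. Moreover $\Prob(\cR_r\cong R)\to\eta\mu(R)$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Since $R[1/p]$ is \'etale, the Fitting ideal of $\Omega_{R/\Z_p}$ contains some $p^c$.
Take $k\ge2c+2$, put $A=R/p^k$, and choose $\kappa$ with $\m_A^\kappa=0$. If
$R'/\m^{\kappa+1}\cong R/\m^{\kappa+1}$, then $R'/p^k\cong A$ by Nakayama's lemma. Such
an isomorphism gives a solution of $f\equiv0\bmod p^k$ in $R^r$, at which the Jacobian
determinant divides $p^c$. By Hensel's lemma there is a unique exact solution congruent
to it modulo $p^{k-c}$. This gives a surjection $R'\to R$. It is an isomorphism,
because $R'$ is generated as a $\Z_p$-module by $\operatorname{rank}R$ elements.

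The same argument with $R'=R$ gives a surjection $\Aut(A)\to\Aut(R)$. Each fibre is in
bijection with the kernel of the Jacobian matrix on $A^r$. The order of this kernel is
the index in $R$ of the ideal generated by the Jacobian determinant. That ideal is the
different of $R$ (Tate, appendix to \cite{MR}), so the index is $|\disc R|_p^{-1}$. Thus
$\#\Aut(A)=\mu(R)^{-1}$.

There are $(1+o(1))|\m_A|^r$ surjections $\Z_p[[x_1,\dots,x_r]]\to A$. Each kills all
the $f_i$ with probability $|\m_A|^{-r}$. Modulo $p^k$ its kernel is minimally generated
by $r$ elements, so the conditional probability that the $f_i$ generate it is
$\prod_{i\le r}(1-p^{-i})$. The expected number of isomorphisms $\cR_r/p^k\to A$
therefore tends to $\eta$, and we divide by $\#\Aut(A)$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $C$ be a ring with $\m_C^2=0$. Conditionally on $\cR_r/\m^2\cong C$, we have
\begin{equation}\label{eq:moment}
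\Exp\,\#\Sur(\cR_r,A)=\#\Sur(C,A/\m_A^2)
\end{equation}
for every finite ring $A$. For any random ring $R'$ with $R'/\m^2\cong C$, the
distribution of $R'/\m^{\kappa+1}$ is a fixed linear function of finitely many of the
moments $\Exp\,\#\Sur(R',A)$ with $\m_A^{\kappa+1}=0$.
\end{lemma}

\begin{proof}
Fix the $f_i$ modulo $\n^2$. The image of each $f_i$ under a surjection to $A$ is then
uniform in a coset of $\m_A^2$, and \eqref{eq:moment} follows. For the second claim,
there are only finitely many possibilities for $R'/\m^{\kappa+1}$. When they are ordered
by size, the matrix counting surjections between them is triangular with nonzero
diagonal.
\end{proof}

In particular, the conditional probability $\nu(R)$ that $\cR_r\cong R$, given
$\cR_r/\m^2\cong R/\m^2$, does not depend on $r$. The ring $\cR_r/\m^2$ is determined by
the coranks of a uniform $r\times(r+1)$ matrix and of its last $r$ columns. So it has a
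limiting probability distribution $\pi$, and Lemma~\ref{lem:mass} says that
\begin{equation}\label{eq:nu}
\pi(R/\m^2)\,\nu(R)=\eta\mu(R).
\end{equation}
Subtracting the probability that the square matrix is invertible from the probability
that the rectangular one has full rank gives
\begin{equation}\label{eq:pi}
\pi(\F_p[x]/x^2)=\eta/(p-1).
\end{equation}

The numbers $\eta\mu(R)$ add up to $1$. To see this it suffices to check that $\cR_r$ is
almost surely finite, flat and reduced. Almost surely each $f_i$ avoids the minimal
primes over $(p,f_1,\dots,f_{i-1})$, and then $\cR_r$ is finite and flat. In that case
$\Z_p[[x_1,\dots,x_r]]$ is finite, flat and generically \'etale over the power series
ring in the $f_i-f_i(0)$. So $\cR_r$ is reduced unless the constant terms lie on a
hypersurface.

\section{Explicit deformation theory: the linear terms}\label{sec:linear}

Put $\ell=\log\log X$ and $y=\exp(\ell^3)$; from now on $\ell$ has only this meaning.
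Primes up to $y$ are \emph{small}, and the others are \emph{large}. Divide $(y,\infty)$
into consecutive intervals of ratio $1+\ell^{-2}$. Call an interval \emph{medium} if it
lies below $\exp(\ell^4)$, and \emph{huge} if it lies above $\exp(\ell^{10})$.

A \emph{box} is specified by a set of small admissible primes and a finite set of
distinct intervals. Its elements are the products of those small primes with one
admissible prime from each interval. Different boxes are disjoint. Let $\delta>0$ be the
density of the admissible primes.

\begin{lemma}\label{lem:boxes}
Given $\eps>0$ there is a $z$ with the following property. For any fixed $n$ and all large
$X$, all but a proportion $\eps$ of the elements of $\cN$ up to $X$ lie in boxes contained
in $[1,X]$ such that
\begin{itemize}
\item[(a)] the small primes include a base consisting of primes up to $z$;
\item[(b)] there are at most $\ell^{1/2}$ small primes, and at most $\ell^{5/4}$ prime
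factors in all;
\item[(c)] there are at least $n$ medium intervals and at least $\delta\ell/2$ huge ones.
\end{itemize}
\end{lemma}

\begin{proof}
The number of squarefree products of admissible primes up to $X$ is asymptotic to
$cX(\log X)^{\delta-1}$ with $c>0$ \cite{serrediv}. Those with an even number of factors
form a positive proportion, as one sees by inserting or removing one fixed prime. So we
may ignore parity. For a random such product $N$, the asymptotic formula has three
consequences. For finitely many fixed admissible $q$, the events $q\mid N$ are
asymptotically independent, of probability $1/(q+1)$. For $d\le X^{1/2}$ we have
$\Prob(d\mid N)\ll1/d$. And $\Prob(d\mid N)\sim1/d$ when $d$ is a product of one or two
distinct admissible primes in $(y,X^{1/\ell}]$.

By the first of these, any set of admissible primes of positive density contains a bounded
factor of $N$ with probability as close to $1$ as we wish. Applying Lemma~\ref{lem:base} a
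bounded number of times gives (a). Markov's inequality gives (b), and Chebyshev's gives
(c). By the Brun--Titchmarsh inequality, the probability that two factors share an
interval is
$$\ll\sum_{q>y}\frac1{q\,\ell^2\log q}+(\log X)^{-\delta}=o(1),$$
the second term accounting for pairs whose product exceeds $X^{1/2}$. Finally, two elements
of a box satisfying (b) have ratio $1+o(1)$, so the boxes that straddle $X$ are negligible.
\end{proof}

Fix such a box, with base $B$, and let $S$ be the set of all admissible primes up to $X$
that are not in $B$. A uniformly random element $N$ of the box is the product of the primes
in $B$, fixed small primes $q_1,\dots,q_s$, and independent uniform primes $q_i\in X_i$ for
$s<i\le r$. Here $X_i$ is the set of admissible primes in the $i$th interval, the intervals
being in increasing order. If that interval ends at $Q$, then $|X_i|\gg Q/(\ell^2\log X)$.
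In case (E) we take $B=\{q_0\}$, so that $r$ is odd. We write $M_{ij}$ for $M_{q_iq_j}$, and
similarly $b_i,h_i,u_i$.

Fix a set $J$ of $n$ medium indices and a set $J'$ of $n$ huge indices, and put
$\cV=J\cup J'$. In what follows $o(1)$ refers to $X\to\infty$, uniformly in the box, with
$z$, $n$ and $\kappa$ fixed. We write $e_p(t)=\exp(2\pi it/p)$.

\begin{lemma}\label{lem:cheb}
Let $K'/\Q$ be Galois, with $K'/K$ a $p$-extension of bounded degree, and suppose that the
product of the primes ramified in $K'$ is at most $\exp(O(\ell^4))$. If $j$ is huge, then the
Frobenius classes of the primes in $X_j$ are equidistributed, up to $o(1)$, among the elements
of $\Gal(K'/\Q)$ that have admissible image in $\Gal(K/\Q)$.
\end{lemma}

\begin{proof}
We have $\log|d_{K'}|\ll\ell^4$. For $\log x\gg(\log|d_{K'}|)^2$, the Chebotarev theorem of
Lagarias and Odlyzko \cite{LO} has error $O(x\exp(-c\sqrt{\log x}))$, apart from the term of a
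possible exceptional zero. By Stark \cite{stark}, such a zero comes from a quadratic subfield.
As $p$ is odd, that subfield lies in the fixed field $K$, so the zero is bounded away from $1$.
\end{proof}

\begin{lemma}\label{lem:sieve}
Let $s<i<j$ and $(t,t')\in\F_p^2\setminus\{0\}$, with $t'=0$ in case (E). For any functions
$\alpha,\alpha'$ bounded by $1$,
$$\Exp\,\alpha(q_i)\alpha'(q_j)\,e_p(tM_{ji}+t'M_{ij})\ll\exp(-c\ell^3),$$
where $c>0$ is a constant.
\end{lemma}

\begin{proof}
Split $X_j$ according to the value of $u_j$. By Lemma~\ref{lem:linear}, the phase then has the
form $\theta_q(\mathfrak q')$. Here $\mathfrak q'$ is a prime of $F$ of norm $q'=q_j$, and the
$\theta_q$, for $q\in X_i$, are distinct ray class characters of $F$ whose conductors have norm
$q^{O(1)}$. Let the two intervals end at $Q\le Q'$.

Landau's bound \cite{landau} for a nonprincipal character modulo $\mathfrak f$ is
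$\sum_{N\mathfrak b\le T}\theta(\mathfrak b)\ll N\mathfrak f\cdot T^{1-\gamma}$, with
$\gamma=\gamma(F)>0$. By duality it gives
$$\sum_{q\in X_i}\Bigl|\sum_{N\mathfrak b\le T}c_{\mathfrak b}\theta_q(\mathfrak b)\Bigr|^2
\ll\bigl(T+Q^{O(1)}T^{1-\gamma}\bigr)\sum|c_{\mathfrak b}|^2.$$
Apply this to the $k$th power of $\sum_{q'}\alpha'(q')\theta_q(\mathfrak q')$, with $T=Q'^k$ and
$k$ a large constant. The right side is $O(Q'^{2k})$. By H\"older's inequality the bilinear sum is
$O(Q^{1-1/2k}Q')$. We conclude because $Q\ge\exp(\ell^3)$, while $\log X=\exp(\ell)$.
\end{proof}

In case (S) we study the $r\times(r+1)$ matrix $(b\,|\,M)$, counting $b$ as a small column. Its
\emph{free} entries are the $M_{ij}$ with $i\ne j$ both large. In case (E) we study the
alternating matrix
$$\widetilde M=\begin{pmatrix}0&h\\-h^t&(u_iM_{ij})\end{pmatrix},$$
with indices $0,\dots,r$, counting $0$ as a small index. Its free entries are those below the
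diagonal with both indices large.

\begin{prop}\label{prop:matrix}
Up to $o(1)$ in total variation, the free entries are uniform, independent of each other, and
independent of the diagonal and of the small rows and columns. With probability $1-o(1)$, the
small rows are linearly independent even after restriction to the huge indices outside $J'$, and
so are the small columns.
\end{prop}

\begin{proof}
Each entry on the diagonal or in a small row or column depends on at most one large prime, as do
the $u_i$. Prescribe all these values, and multiply the indicator function of this event by a
nontrivial additive character of the free entries. On fixing all but two of the primes,
Lemma~\ref{lem:sieve} bounds the expectation by $O(\exp(-c\ell^3))$. There are
$p^{O(r^2)}=\exp(O(\ell^{5/2}))$ choices of values and character, so the first claim follows.

Fix a nontrivial combination of the small rows, or of the small columns. Its entries at the huge
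indices $j$ are independent, since each depends only on $q_j$. We claim that each is nonzero with
probability bounded below. All the fields below satisfy Lemma~\ref{lem:cheb}.

In case (S), a combination of columns has entry $y_{q_j}(\rho_v)/\eps$ for a tangent vector $v$
supported on the small indices, and Lemma~\ref{lem:linear}(i) applies. A combination of rows has
nonzero entry exactly when a certain class $\sum\lambda_ig_{q_i}$ is nonzero on $G_{q_j}$. This class
is ramified at some $q_i$, so it maps $G_K$ onto $W(1)$.

In case (E), the entry is $\lambda_0h_j-u_j\sum_{1\le i\le s}\lambda_iM_{ji}$. The sum is either
empty or of the form $y_{q_j}(\rho_v)/\eps$. In the latter case it is equidistributed, and independent
of the event $h_j\ne0$, by parts (i) and (iv) of Lemma~\ref{lem:linear}. If $\lambda_0=0$ we ask that
the sum be nonzero. Otherwise we ask that it vanish and that $h_j\ne0$.

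This proves the claim. There are at most $p^{s+1}$ combinations and $\gg\ell$ huge indices, so a union
bound completes the proof.
\end{proof}

We now attach to $N$ a \emph{system} $f=(f_1,\dots,f_r)$ in $\Z_p[[x_1,\dots,x_r]]$. In case (S) we
take $f_i=Y_{q_i}$. In case (E) we choose $j_0\in J$ and do the same, except that $f_{j_0}=H$. Let
$R(f)$ be the quotient by $f$. Let $L$ be the matrix of $f$ modulo $\n^2$ in the basis
$p,x_1,\dots,x_r$, and let $L_x$ consist of its last $r$ columns. Let $\cK$ be the kernel of $L$, which
is dual to $\m/\m^2$ for $R(f)$, and let $\cC$ be the left kernel of $L_x$. Call $f$ \emph{generic} if
\begin{itemize}
\item[(G1)] every nonzero $\lambda\in\cC$ has a nonzero coordinate in $J'$;
\item[(G2)] for every nonzero $v\in\cK$, there are at least $\kappa$ indices $j\in J$ such that
$v_j\ne0$ and $\lambda_j=0$ for all $\lambda\in\cC$.
\end{itemize}

\begin{prop}\label{prop:tangent}
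There are numbers $\eps_n\to0$, depending only on $p$ and $\kappa$, for which the following hold.

In case (S), $\Prob(R_N/\m^2\cong C)=\pi(C)+o(1)$ for every $C$, and $f$ is generic outside an event of
probability $\eps_n+o(1)$.

In case (E), the kernel of $M$ is a line $\F_pv$ with $h\cdot v\ne0$ with probability $\eta^-+o(1)$, and is
a line $\F_pv$ with $h\cdot v=0$ with probability $\eta^-/(p-1)+o(1)$. In the second event, apart from
probability $\eps_n+o(1)$, there is a first index $j_0\in J$ with $v_{j_0}\ne0$, and the system attached to
$j_0$ is generic.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:matrix} we may take the free entries to be uniform and the others to be fixed, with
the small rows and columns independent as stated there.

\emph{Case (S).} Let $\cC_0\subset\F_p^r$ be the annihilator of the small columns of $M$, and let
$\cK_0\subset\F_p^{r+1}$ be the kernel of the small rows of $L$. They have dimensions $r-s$ and $r+1-s$. Take
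independent $\lambda^1,\dots,\lambda^a\in\cC_0$ and a nonzero $v\in\cK_0$. They can lie in $\cC$ and $\cK$
only if the $\lambda^t$ remain independent, and $v$ remains nonzero, on the large indices. Choose a set $Z$ of
at most $a+1$ large indices on which this is so. For each large $i\notin Z$, the equation $(Lv)_i=0$ determines
one free entry in row $i$ and a column from $Z$. The equations $(\lambda^tM)_i=0$ determine $a$ free entries in
column $i$ and rows from $Z$. Hence
\begin{equation}\label{eq:bounds}
\Prob(\text{all }\lambda^t\in\cC)\le p^{-a(r-s-a-1)},\qquad
\Prob(\text{all }\lambda^t\in\cC,\ v\in\cK)\le p^{-(a+1)(r-s-a-1)}.
\end{equation}

If the $\lambda^t$ remain independent on the large indices after any one of these is deleted, then the first
probability is exactly $p^{-a(r-s)}$. This holds for all but a proportion $O_a(rp^{2s-r})$ of the tuples. So the
expected number of independent $a$-tuples in $\cC$ tends to $1$. For the left kernel of $L$ the same argument
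gives $p^{-a}$. These are the limiting moments for uniform matrices, and they determine the limiting laws of the
two coranks (\cite{wood}, Thm.~3.1). Since $\dim\ker L-\dim\ker M\in\{0,1\}$, the two laws determine the joint
law. This proves the first assertion.

For uniform $(v,\lambda^1,\dots,\lambda^a)\in\cK_0\times\cC_0^a$, the coordinates in $\cV$ are independent and
uniform. Call the tuple bad if $(v_j,\lambda_j^1,\dots,\lambda_j^a)$ fails to take every value at least
$\kappa+1$ times on each of $J$ and $J'$. The proportion of bad tuples tends to $0$ as $n\to\infty$. If
$\dim\cC=a$ and $f$ is not generic, then some nonzero $v\in\cK$ forms a bad tuple with a basis of $\cC$. By
\eqref{eq:bounds}, the probability of this is at most $p^{(a+1)^2+1}$ times the proportion of bad tuples. As
$\dim\cC$ has a limiting law, the second assertion follows.

\emph{Case (E).} View $\widetilde M$ as an alternating form, and let $U$ be the span of the small basis vectors.
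The space $U^\perp$ is fixed, and $U$ meets the radical trivially. So the radical is isomorphic to that of the
induced form on $U^\perp/(U\cap U^\perp)$. The induced form is uniformly distributed, on a space of dimension at
least $r-2s-1$. The same applies to $(u_iM_{ij})$.

A large uniform alternating matrix of even size is invertible with probability tending to $\eta^-$. One of odd size
has corank one with probability tending to $\eta^-/(1-p^{-1})$. Now $\widetilde M$ is invertible exactly when
$\ker M$ is a line on which $h$ is nonzero. This gives the two probabilities.

In the second event, $\ker\widetilde M$ is two dimensional. A given independent pair in $U^\perp$ lies in this
kernel with probability at most $p^{-2(r-s-2)}$, by the argument for \eqref{eq:bounds}. As before, apart from
probability $\eps_n+o(1)$, the coordinates of a basis of the kernel take every value in $\F_p^2$ at least
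$\kappa+1$ times on each of $J$ and $J'$. Take as basis $(0,v)$ and $(1,w)$, with $w_{j_0}=0$. Since $v_{j_0}\ne0$,
row $j_0$ of $M$ is a combination of the others, so $\cK$ is spanned by $(0,v)$. The line $\cC$ is spanned by the
vector with entries $u_iw_i$ for $i\ne j_0$, and $1$ at $j_0$. Conditions (G1) and (G2) follow.
\end{proof}

\section{Explicit deformation theory: the higher terms}\label{sec:higher}

In this section we fix the primes $q_i$ with $i\notin\cV$, and let only those with $i\in\cV$ vary. All estimates are
uniform in the fixed primes.

Work in the power series ring on the variables $x_q$, where $q$ is a fixed prime or lies in some $X_j$ with $j\in\cV$,
setting the other variables to zero. Choose a maximal invertible square submatrix of $(M_{ij})_{i,j\notin\cV}$. By the
implicit function theorem, we may solve the equations $Y_q=0$ labelled by its rows for the variables labelled by its
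columns. Let $Y_q'$ and $H'$ be the results of substituting the solution into $Y_q$ and $H$.

Now choose the varying primes, and set the unused variables to zero. The system $f$ is replaced by a square system $f'$,
with $R(f')=R(f)$, whose rows and columns both include $\cV$. Its linear part $L'$ is a Schur complement of $L$. So its
two kernels are identified with $\cK$ and $\cC$, and their coordinates in $\cV$ are unchanged. By construction:
\begin{quote}
$(*)$ The coefficient of a monomial in $f_i'$ depends only on the varying primes whose variables occur in that monomial,
and on $q_i$ if $i\in\cV$.
\end{quote}

The next result is the heart of the paper.

\begin{prop}\label{prop:key}
Let $2\le k\le\kappa$, let $i_0\in J'$, and let $j_1,\dots,j_k\in J$ be distinct. For $q\in X_{i_0}$ and
$\mathbf z=(z_1,\dots,z_k)\in X_{j_1}\times\dots\times X_{j_k}$, let $c(q,\mathbf z)\in\F_p$ be the coefficient of
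$x_{z_1}\cdots x_{z_k}$ in $Y_q'$, reduced modulo $p$. Let $\alpha_0,\dots,\alpha_k$ be functions of $(q,\mathbf z)$
bounded by $1$, with $\alpha_0$ independent of $q$ and $\alpha_l$ independent of $z_l$. Then for $t\in\F_p^\times$,
$$\Exp\,e_p(t\,c(q,\mathbf z))\prod_{l=0}^k\alpha_l(q,\mathbf z)=o(1),$$
uniformly in the $\alpha_l$.
\end{prop}

\begin{proof}
\emph{Step 1: monochromatic grids.} Colour $\mathbf z$ by the following data. For each $T\subset\{1,\dots,k\}$, record
modulo $p$ the coefficient of $\prod_{l\in T}x_{z_l}$ in $Y_{q_i}$ for every $i\notin\cV$, in $Y_{z_l}$ for every
$l\notin T$, and in $H$ in case (E). There are at most $p^{2^k(r+1)}$ colours.

Fix $m\ge2$ and $\gamma>0$. By $k$ applications of H\"older's inequality, a subset of density $\sigma$ in a product of $k$
sets contains a proportion at least $\sigma^{m^k}$ of all $m\times\dots\times m$ arrays. So it contains a grid
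$Z_1\times\dots\times Z_k$ with all $|Z_l|=m$, provided that each of the sets has more than $km^2\sigma^{-m^k}$ elements.
For $\sigma=\gamma p^{-2^k(r+1)}$ this bound is $\exp(O(\ell^{5/4}))$, whereas $|X_{j_l}|\ge\exp(\ell^3/2)$. Removing grids
one at a time, we partition all but a proportion $\gamma$ of the points $\mathbf z$ into monochromatic grids.

Consider one such grid. By $k+1$ applications of the Cauchy--Schwarz inequality, the $2^{k+1}$th power of the modulus of our
average over $X_{i_0}\times Z_1\times\dots\times Z_k$ is at most
\begin{equation}\label{eq:box}
\Exp_{z_l,z_l'\in Z_l}\bigl|\Exp_{q\in X_{i_0}}e_p(t\,\Delta c(q))\bigr|^2.
\end{equation}
Here $\Delta c(q)$ is the alternating sum of $c(q,\cdot)$ over the cube $\prod_l\{z_l,z_l'\}$. The cubes with $z_l=z_l'$
for some $l$ contribute at most $k/m$. We show that for any other cube the inner average is $o(1)$. Letting $m\to\infty$
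and $\gamma\to0$ will then finish the proof.

\emph{Step 2: a representation attached to a cube.} Let $E=\F_p[\eps_1,\dots,\eps_k]/(\eps_1^2,\dots,\eps_k^2)$, and write
$\eps_T=\prod_{l\in T}\eps_l$. Define $\theta:\Lambda\to E$ by
$$x_{z_l}\mapsto\eps_l,\qquad x_{z_l'}\mapsto-\eps_l,$$
sending all other variables to $0$. For any $G\in\Lambda$, the coefficient of $\eps_T$ in $\theta(G)$ is the alternating sum,
over $\prod_{l\in T}\{z_l,z_l'\}$, of the coefficients of the corresponding squarefree monomials in $G$. If $T$ is nonempty and
those coefficients are all equal modulo $p$, the sum vanishes. If $T$ is empty and $G\in\n$, it vanishes as well.

Since the grid is monochromatic, $\theta$ therefore kills $H$ and the $Y_{q_i}$ with $i\notin\cV$. Moreover $\theta(Y_{z_l})$
and $\theta(Y_{z_l'})$ are multiples of $\eps_l$. So $\theta$ kills $x_qY_q$ for every $q\in S$. By
Proposition~\ref{prop:pres} it defines a representation
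$$\rho_\theta:G_\Q\to\GL_2(E).$$
This is unramified away from $p$, $N_0$, $B$ and the $2k$ primes of the cube. In particular it is unramified at the fixed primes
outside $B$, however large they are. Since $\theta$ kills the equations that we eliminated,
$\theta(Y_q')=\theta(Y_q)=y_q(\rho_\theta)$. Thus $\Delta c(q)$ is the coefficient of $\eps_1\cdots\eps_k$ in $y_q(\rho_\theta)$.

\emph{Step 3: its image.} Inertia at $z_l$ gives an element $1+\eps_lw$ of the image, where $w\in M_2(E)$ reduces to a nonzero
multiple of $E_{12}$. Taking conjugates and products, we obtain such elements with $w$ reducing to any given element of $W$. The
commutator of $1+\eps_Tw$ and $1+\eps_{T'}w'$ is $1+\eps_T\eps_{T'}[w,w']$, and $[W,W]=W$. So the image of $\rho_\theta$ contains
$1+\eps_1\cdots\eps_kW$.

Multiplying $\rho_\theta(\phi_q)$ by $1+\eps_1\cdots\eps_kw$ preserves admissibility, and adds $\eps_1\cdots\eps_kw_{22}$ to $y_q$.
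Hence the top coefficient of $y_q$ is equidistributed in $\F_p$ over the admissible elements of the image. The primes of the cube are
medium, so Lemma~\ref{lem:cheb} applies to the field cut out by $\rho_\theta$. The inner average in \eqref{eq:box} is therefore $o(1)$.
\end{proof}

In the next statement all the large primes vary again. In case (E), the index $j_0$ is fixed.

\begin{prop}\label{prop:moments}
Let $\cE$ be an event that is determined by $R(f)/\m^2$ and the images of $\cK$ and $\cC$ in $\F_p^\cV$. Suppose that on $\cE$ the system
$f$ is generic and $R(f)/\m^2\cong C$. Then for every finite ring $A$ with $\m_A^{\kappa+1}=0$,
$$\Exp\bigl(1_\cE\,\#\Sur(R(f),A)\bigr)=\Prob(\cE)\,\#\Sur(C,A/\m_A^2)+o(1).$$
Consequently, if $R$ and $\kappa$ are as in Lemma~\ref{lem:mass} and $C=R/\m^2$, then
$$\Prob(\cE\text{ and }R(f)\cong R)=\Prob(\cE)\,\nu(R)+o(1).$$
\end{prop}

\begin{proof}
The second claim follows from the first by Lemmas~\ref{lem:mass} and~\ref{lem:moments}. For the first, fix the primes outside $\cV$ and pass
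to $f'$. If $\cE$ can occur, then $(M_{ij})_{i,j\notin\cV}$ has corank at most $\dim\m_C+2n$. So the size $d$ of $f'$ is bounded, there are
boundedly many possibilities for $L'$, and $\cE$ is a union of events on which $L'$ is constant. Let $\cE'$ be one of these. By induction it
suffices to show that if $I=\m_A^k\ne0$ and $\m_A^{k+1}=0$, with $2\le k\le\kappa$, then
\begin{equation}\label{eq:step}
\Exp\bigl(1_{\cE'}\,\#\Sur(R(f'),A)\bigr)=\Exp\bigl(1_{\cE'}\,\#\Sur(R(f'),A/I)\bigr)+o(1).
\end{equation}

Let $a$ run over the elements of $\m_A^{\oplus d}$ that generate $A$, and let $\lambda$ run over the $d$-tuples of functionals on the
$\F_p$-vector space $I$. Then
$$\#\Sur(R(f'),A)=|I|^{-d}\sum_\lambda\sum_a1_{f'(a)\in I^{\oplus d}}\;e_p\Bigl(\sum_i\lambda_i(f_i'(a))\Bigr).$$
The term $\lambda=0$ equals $\#\Sur(R(f'),A/I)$. Translating $a$ by $a'\in I^{\oplus d}$ adds $L_x'a'$ to $f'(a)$, so the sum over $a$ vanishes
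unless $\lambda L_x'=0$. It remains to show that each pair $(\lambda,a)$ with $\lambda\ne0$ and $\lambda L_x'=0$ contributes $o(1)$ on average.
We may assume that the linear part of $f'$ vanishes at $a$ modulo $\m_A^2$, since otherwise the term is zero.

By (G1) there is an $i_0\in J'$ with $\lambda_{i_0}\ne0$. So $(w_1,\dots,w_k)\mapsto\lambda_{i_0}(w_1\cdots w_k)$ is a nonzero multilinear form on
$\m_A/\m_A^2$. Any nonzero functional $\xi$ on $\m_A/\m_A^2$ gives a nonzero element of $\cK$, with coordinates $\xi(p)$ and $\xi(a_j)$. By (G2),
there are at least $\kappa$ indices $j\in J$ with $\xi(a_j)\ne0$ and $\lambda_j=0$. Filling the arguments of the multilinear form one at a time, we
find distinct $j_1,\dots,j_k\in J$ with
$$\lambda_{j_1}=\dots=\lambda_{j_k}=0,\qquad t:=\lambda_{i_0}(a_{j_1}\cdots a_{j_k})\ne0.$$

Fix all the varying primes except the $k+1$ indexed by $i_0,j_1,\dots,j_k$. Extend each $e_p\circ\lambda_i$ to a character of the additive group of
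$A$, taking the trivial character when $\lambda_i=0$. The phase then factors over the monomials in the $f_i'$, and monomials of degree greater than
$k$ vanish at $a$. By $(*)$, a remaining factor can depend on all $k+1$ primes only if it comes from one of the rows $i_0,j_1,\dots,j_k$. The rows
$j_l$ carry the trivial character. In row $i_0$ the only such monomial is $x_{j_1}\cdots x_{j_k}$, and it contributes $e_p(t\,c(q,\mathbf z))$.

The condition $f'(a)\in I^{\oplus d}$ involves only monomials of degree less than $k$, whose coefficients depend on at most $k$ of the primes.
Expanding it in additive characters of $(A/I)^{\oplus d}$ writes it as an average of products $\prod_l\alpha_l$ as in Proposition~\ref{prop:key}. The
indicator function of $\cE'$ is also such a product, since each entry of $L'$ depends on at most two primes and $k\ge2$. Proposition~\ref{prop:key} now
gives \eqref{eq:step}.
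\end{proof}

\section{Proving the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:S} and Corollary~\ref{cor:fields}]
Given $R$, choose $\kappa$ as in Lemma~\ref{lem:mass}. In a box satisfying Lemma~\ref{lem:boxes} we have $R(f)=R_N\cong\T_N$, by \eqref{eq:RN} and
Proposition~\ref{prop:RT}. Let $\cE$ be the event that $f$ is generic and $R_N/\m^2\cong R/\m^2$. Propositions~\ref{prop:tangent} and~\ref{prop:moments},
together with \eqref{eq:nu}, give
$$\Prob(\T_N\cong R)=\pi(R/\m^2)\nu(R)+O(\eps_n)+o(1)=\eta\mu(R)+O(\eps_n)+o(1).$$
Sum over the boxes, and let $X\to\infty$, then $n\to\infty$, then $\eps\to0$. We saw in Section~\ref{sec:random} that the densities add up to $1$.

For the corollary, write a given finite extension as $\Q_p(\vartheta)$ with $\vartheta$ integral, and take $R=\Z_p[p\vartheta]$. The last assertion holds
because finitely many rings $R$ account for density greater than $1-\eps$.
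\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Part (i) is Proposition~\ref{prop:RT}. In a box satisfying Lemma~\ref{lem:boxes}, the relation $H$ eliminates $p$ from the cotangent space of $R_N$, which
is therefore dual to $\ker M$. So $N\in\cN^\reg$ exactly when $\ker M$ is a line $\F_pv$. By Proposition~\ref{prop:tangent}, $\cN^\reg$ has density
$$\eta^-+\frac{\eta^-}{p-1}=\prod_{i\ge1}(1-p^{-2i-1}).$$
If $h\cdot v\ne0$, then $p$ generates the maximal ideal and $R_N=\Z_p$. This proves (ii) for $K'=\Q_p$. If $h\cdot v=0$, then $R_N/\m^2\cong\F_p[x]/x^2$.

Now let $R=\Of_{K'}$ be ramified. For $j_0\in J$, let $\cE_{j_0}$ be the event that the system $f$ attached to $j_0$ is generic, that
$R(f)/\m^2\cong\F_p[x]/x^2$, and that $j_0$ is the first index in $J$ at which a generator of $\cK$ is nonzero. On this event $R(f)$ is a discrete valuation
ring that surjects onto $R_N$. Hence $N\in\cN^\reg$, and $R(f)=R_N$ by Proposition~\ref{prop:RT}. The events $\cE_{j_0}$ are disjoint. By
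Proposition~\ref{prop:tangent} they cover the event that $\ker M$ is a line with $h\cdot v=0$, apart from probability $\eps_n+o(1)$. Applying
Proposition~\ref{prop:moments} to each of them, we obtain
$$\Prob(N\in\cN^\reg,\ \T_N\cong R)=\frac{\eta^-}{p-1}\,\nu(R)+O(\eps_n)+o(1).$$
By \eqref{eq:nu} and \eqref{eq:pi}, we have $\nu(R)=(p-1)\mu(R)$. Summing over the boxes and passing to the limit proves (ii).

Finally, Serre's mass formula \cite{serremass} states that $\sum\mu(\Of_{K'})=p^{1-e}$, the sum being over the finitely many isomorphism classes of totally
ramified extensions of degree $e$. Part (iii) follows on dividing $\eta^-p^{1-e}$ by $\eta^-/(1-p^{-1})$.
\end{proof}

\section{Examples}

Take $p=5$ and $N_0=11$ in Theorem~\ref{thm:E}, so that $N$ is a product of an even number of distinct primes congruent to $\pm2$ modulo $5$. Then $\cN^\reg$ has
density $0.9916\ldots$. The levels in $\cN^\reg$ with $K_f=\Q_5$ have density $0.7933\ldots$ in $\cN$. Each of $\Q_5(\sqrt5)$ and $\Q_5(\sqrt{10})$ accounts for a
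further $0.0793\ldots$, and the ramified cubic extension for $0.0317\ldots$.

Take $p=7$ in Theorem~\ref{thm:S}, and let $\rhobar$ be the representation on the $7$-torsion of the elliptic curve $X_0(11)$. For a proportion
$\eta=0.8367\ldots$ of levels there is a single newform giving rise to $\rhobar$. For each $m\ge1$, the ring $\{(a,b)\in\Z_7^2:a\equiv b\bmod7^m\}$ has discriminant
$7^{2m}$ and two automorphisms. So for a proportion $\eta/(2\cdot7^{2m})$ of levels there are exactly two such newforms, both defined over $\Z_7$, whose eigenvalues
at the primes not dividing $77N$ are congruent modulo $7^m$ but not modulo $7^{m+1}$.

\end{document}
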